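# DIFFERENTIATION OF SRB STATES FOR LATTICES OF COUPLED HYPERBOLIC FLOWS.

Claude

*Autonomous unpublished manuscript*

> **Abstract.** *Place at each site of $\Lambda\subset\mathbf Z^d$ a copy of a volume preserving Anosov flow whose contraction strongly dominates its expansion, and whose strong foliations are not jointly integrable. Couple the copies by an arbitrary small vector field $V+aX$ of finite range, which may be dissipative at every site. The resulting flow $(f_a^t)$ has a unique SRB state $\rho_a$, which mixes exponentially. For local observables $A$ the function $a\mapsto\rho_a(A)$ is differentiable, and its derivative is the exponentially convergent integral*
> $$\int_0^\infty dt\int\rho_a(dx)\,X(x)\cdot\nabla_x(A\circ f_a^t)$$
> *The size of the coupling and all estimates are independent of $\Lambda$, which may be the whole lattice.*

**1. Introduction.**

Let $(f^t)$ be a flow on a space with a volume $m$. We call an invariant probability measure $\rho$ an SRB state if
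$$\lim_{t\to\infty}\frac1t\int_0^tA(f^sx)\,ds=\rho(A)\tag{1}$$
for all continuous $A$ and all $x$ in a set of positive volume. Ruelle [22] proved that the SRB state of an Axiom A attractor depends differentiably on the vector field, and computed the derivative. His motivation was the linear response of the large systems of statistical mechanics. He noted that it is unexplained how such a response can coexist with the instability of general dynamical systems.

Large systems in continuous time fall outside the Axiom A theory even when their constituents are hyperbolic. A product of $N$ Anosov flows has $N$ neutral directions and is not structurally stable if $N\ge2$. A coupling makes these directions weakly expanding or contracting, in a way that we cannot control. Moreover, a dissipative coupling changes volumes at a rate proportional to $N$. Direct perturbation arguments in Sobolev spaces therefore allow only couplings which vanish as $N\to\infty$.

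We prove here, for an open class of volume preserving constituents, that every weak local coupling has an SRB state with exponential mixing and linear response, uniformly in $N$ and also for $N=\infty$. This is Theorem A. The proof adds to the dynamics a noise along stable manifolds, which does not affect the distant future. The resulting process has smooth densities, and Theorem B says that they remain uniformly Gibbsian. The main tool is an inequality of Lasota–Yorke type for relative entropy, with constants independent of the dimension.

**2. Differentiability of SRB states for extended systems.**

Smooth response for a single Anosov flow was obtained by transfer operator methods in [6]; see [2] for a survey of linear response. In discrete time a product of hyperbolic systems is again hyperbolic, and there is an extensive theory of coupled map lattices [5], [19], [4], [14], which includes linear response [3], [12].

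Less is known in the presence of neutral directions. Dolgopyat [9] proved differentiability at the unperturbed system for elements of rapidly mixing abelian Anosov actions, in fixed dimension. Tsujii and Zhang [25] recently obtained a unique physical measure, with exponential convergence, for all diffeomorphisms near the time-one map of a generic volume preserving Anosov flow in dimension three. Coupled hyperbolic flows appear as models of heat conduction in [10], where the coupling tends to zero, and in [23]. We know of no earlier proof of mixing or of linear response for an infinite lattice of hyperbolic flows with a general coupling of fixed size.

Several ideas below are borrowed. Nonintegrability as a source of cancellations is due to Dolgopyat [8]. We use it in a form close to Tsujii's transversality [24], together with averaging along stable leaves as in [17]. The separate treatment of small and large scales follows the pattern of [14]. Lemma 16 is a curved version of the submodularity of the entropy of sums [13]. The calculus of Section 14 comes from [1], [18], [21].

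**3. The lattice system.**

Let $(g^t)$ be a $\mathcal C^\infty$ Anosov flow on a compact connected manifold $M$, with generator $\mathcal X$ and splitting $E^s\oplus\mathbf R\mathcal X\oplus E^u$. We assume:

(H1) $(g^t)$ preserves a smooth volume $m$ with $m(M)=1$, and $E^s$, $E^u$ are not jointly integrable.

(H2) For some integer $r\ge7$ and some $t>0$ we have $\sup\|Tg^t|E^s\|\cdot(\sup\|Tg^t\|)^r<1$.

These are open conditions among volume preserving flows. The Appendix gives examples for every $r$. We use three known consequences. The bundle $E^s$ is $\mathcal C^r$, by the section theorem [11]. Every strong stable leaf is dense [20]. Finally, by [7], Theorem 1,
$$|m(\varphi\cdot\psi\circ g^t)-m(\varphi)m(\psi)|\le Ce^{-ct}\|\varphi\|_{\mathcal C^1}\|\psi\|_{\mathcal C^1}\tag{2}$$

Fix $d\ge1$ and a range $R_0$. Let $\Lambda\subset\mathbf Z^d$ be finite or infinite, and write $m$ also for the product measure on $M^\Lambda$. For $i\in\Lambda$ let $V_i(x),X_i(x)\in T_{x_i}M$ be $\mathcal C^\infty$ functions of the $x_j$ with $|j-i|\le R_0$. For $|a|\le1$ the equations
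$$\frac{dx_i}{dt}=\mathcal X(x_i)+V_i(x)+aX_i(x)\tag{3}$$
define a flow $(f_a^t)$ on $M^\Lambda$.

A *local observable* $A$ is a $\mathcal C^\infty$ function of finitely many $x_i$. We write $C_A$ for a constant of the form $C(1+D)^C\|A\|_{\mathcal C^{r+1}}$, where $D$ is the diameter of the set of these sites. We define $C_{AB}$ similarly for a pair of observables.

**4. Theorem A.**

*Assume* (H1) *and* (H2). *There are $\epsilon,\gamma,C>0$, depending only on $(g^t),r,d,R_0$, with the following property. If all $V_i,X_i$ have $\mathcal C^{r+1}$ norm at most $\epsilon$, then $(f_a^t)$ has an invariant probability measure $\rho_a$ such that, for local observables $A,B$ and $t\ge0$:*

(i) *Relation* (1) *holds with $\rho=\rho_a$ for $m$-almost all $x$, and*
$$|m(B\cdot A\circ f_a^t)-m(B)\rho_a(A)|+|\rho_a(B\cdot A\circ f_a^t)-\rho_a(B)\rho_a(A)|\le C_{AB}e^{-\gamma t}\tag{4}$$

(ii) *The function $a\mapsto\rho_a(A)$ is $\mathcal C^{r-6}$, with norm at most $C_A$, and*
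$$\frac d{da}\rho_a(A)=\int_0^\infty\kappa_a(t)\,dt,\qquad\kappa_a(t)=\sum_{i\in\Lambda}\int\rho_a(dx)\,X_i(x)\cdot\nabla_{x_i}(A\circ f_a^t)\tag{5}$$
*where $|\kappa_a(t)|\le C_Ae^{-\gamma t}$.*

(iii) *If two such systems agree within distance $R$ of the sites of $A$, their functions $a\mapsto\rho_a(A)$ differ by at most $C_Ae^{-\gamma R}$ in $\mathcal C^{r-6}$.*

No assumption is made on the divergence of the coupling, on translation invariance, or on the central Lyapunov exponents. By (iii), the states and their derivatives have a thermodynamic limit which does not depend on boundary conditions.

[The restrictive hypothesis is (H2). It forces $\dim E^u>r\dim E^s$, so that geodesic flows are not covered.]

**5. Corollary.**

*The susceptibility $\int_0^\infty e^{i\omega t}\kappa_a(t)\,dt$ is holomorphic for $\operatorname{Im}\omega>-\gamma$, whatever $\Lambda$ is. If all $V_i$ are divergence free, then $\rho_0=m$ and the Green–Kubo formula holds:*
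$$\frac d{da}\rho_a(A)\Big|_{a=0}=-\int_0^\infty dt\sum_im\big(\operatorname{div}X_i\cdot A\circ f_0^t\big)$$

This follows from (4), (5) and an integration by parts. Theorem A will be deduced from Theorem B, whose statement requires some preparation.

**6. Quasilocal families.**

Until Section 20, $\Lambda$ is finite and has $N$ sites. An *admissible system* is a vector field
$$F_t=\sum_i\big(\mathcal X(x_i)+b_iV_i(t,x,a_i)\big),\qquad|a_i|\le1,\quad0\le b_i\le1$$
Here the $V_i$ have range $R_0$, are smooth in $(x,a_i)$ with $\mathcal C^{r+1}$ norm $O(\epsilon)$, and are piecewise constant in $t$. We fix a large $T$, and denote by $f_n$ the evolution from time $nT$ to time $(n+1)T$. Constants $C,c>0$ never depend on $\Lambda$ or on the admissible system. We write $o(1)$ for a quantity which tends to $0$ with $\epsilon$, with the same uniformity.

Choose $\mathcal C^r$ vector fields $S^1,\dots,S^\ell$ spanning $E^s$. Put $\mathbf T=(\mathbf R/2\pi\mathbf Z)^\ell$ and $\hat M=M\times\mathbf T$, with points $z=(x,\theta)$ and normalized volume again called $m$. The parameters $a_i,b_i$ are regarded as further variables at site $i$ which do not move. A metric on $M$ will be chosen in Section 12, and products carry the product metric.

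At each site fix finitely many smooth vector fields $Z$ with $\sum(Z\varphi)^2=|\nabla\varphi|^2$. We take these to be fields on $M$, together with the coordinate fields of the angles and parameters. Indices such as $i,j,l$ will stand for a site together with a label of finite range.

A family of functions $\varphi_{i_1\dots i_h}$ is *quasilocal of order $q$* if, for $q'\le q$, the sums
$$\sum e^{3\operatorname{diam}\{i_1,\dots,i_h,j_1,\dots,j_{q'}\}}\sup|Z_{j_1}\cdots Z_{j_{q'}}\varphi_{i_1\dots i_h}|$$
are bounded by a constant. In these sums any one index is held fixed and the others vary. The family is *small* if the bound is $o(1)$. By embedding $M$ in a Euclidean space we apply these terms to maps, to bundle maps, and to families of vector fields.

The Leibniz and chain rules show that quasilocality is preserved by products with a common index, by contractions, and by composition with quasilocal maps. By Schur's test, a quasilocal family whose indices are divided into two nonempty groups defines a bounded operator between $\ell^2$ spaces. Gronwall's inequality for the variational equations shows that $f_n^{\pm1}$ differs from the product map $g^{\pm T}$ by a small family of order $r+1$.

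For extensive quantities we use the seminorms
$$|u|_p^2=\sup_i\ \sup\Big[(Z_iu)^2+\sum_j\langle i-j\rangle_p^2(Z_jZ_iu)^2\Big],\qquad\langle j\rangle_p=(1+|j|/p)^p\tag{6}$$
They increase with $p$. The sums $\sum_j|Z_jZ_iu|$, and therefore the operator norm of the Hessian of $u$, are at most $C|u|_d$.

**7. The stable bundle.**

Write $TM=E^s\oplus E'$ with $E'$ smooth, and split the tangent bundle of $M^\Lambda$ accordingly. Let $Tf_n=\begin{pmatrix}\mathsf a&\mathsf b\\ \mathsf c&\mathsf d\end{pmatrix}$ in this splitting. The graphs of maps $\Gamma_n:E^s\to E'$ form an invariant sequence of bundles if
$$\Gamma_n=\mathsf d^{-1}\big[(\Gamma_{n+1}\circ f_n)(\mathsf a+\mathsf b\Gamma_n)-\mathsf c\big]\tag{7}$$

By (H2) there are $\chi_s>r\chi_u>0$ with $\|Tg^t|E^s\|\le Ce^{-\chi_st}$ and $\|Tg^t\|\le Ce^{\chi_ut}$. Without coupling we have $\mathsf c=0$, and $\mathsf a$, $\mathsf d^{-1}$ are block diagonal with norms $O(e^{-\chi_sT})$ and $O(1)$. Write these cocycles and $g^T$ as products of time-one factors. Each derivative then costs a factor $e^{\chi_uT}$, up to powers of $T$. Hence $\Gamma\mapsto\mathsf d^{-1}(\Gamma\circ g^T)\mathsf a$ has norm $O(T^Ce^{(r\chi_u-\chi_s)T})$ on quasilocal families of order $r$.

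This bound uses only the quasilocal norms of the derivatives of $\mathsf a$, $\mathsf d^{-1}$, $g^T$. The coupling therefore changes it by $o(1)$, and $\mathsf c$ is small. For large $T$ and small $\epsilon$, the right-hand side of (7) is thus a contraction of a ball of sequences, and (7) has a small solution of order $r$.

Let $S_{n,l}$ be the images under $1+\Gamma_n$ of the one-site fields $S^h(x_i)$. We often omit $n$. These fields have three properties.

(a) They depend only on $F_t$ for $t\ge nT$. If $b_i=0$ outside some set, the sites at distance $>R_0$ from this set split off as uncoupled factors. Both facts follow from uniqueness in (7).

(b) The brackets $[S_j,S_l]$ are combinations of the $S_i$ with quasilocal coefficients. Indeed the Frobenius tensor of the graph bundle is invariant, and one step multiplies its norm by at most $Ce^{-2\chi_sT}+o(1)<1$, so that it vanishes. The coefficients are read off from the $E^s$ components.

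(c) We have $S_{n,l}(\psi\circ f_n)=\sum_jJ_{lj}\,(S_{n+1,j}\psi)\circ f_n$, where $J$ satisfies the same bounds as $\mathsf a$. Consequently composition with $f_n$ reduces by a factor at least $2$ each of the quantities
$$[\psi]=\max_{j,l}\sup(|S_l\psi|+|S_jS_l\psi|),\qquad\max_l\sum_{|I|\le r-1}\sup|Z_IS_l\psi|\tag{8}$$
Here $Z_I$ denotes a product of $|I|$ of the fields $Z_i$.

**8. An auxiliary process.**

We attach angles $\theta_i\in\mathbf T$ to the sites. Using the fields $S_i^h$ at time $(n+1)T$, put
$$K^h=\sum_i\Big(\cos\theta_i^h\;S_i^h-\sin\theta_i^h\,(\operatorname{div}S_i^h)\frac\partial{\partial\theta_i^h}\Big),\qquad h=1,\dots,\ell$$
These fields are divergence free. Let $\Psi$ be the composition of their time-one maps. It differs from its uncoupled version, which is a product map, by a small family of order $r-1$. For a family $Y=(Y_l)$ of vector fields write $\Delta_Y=\sum(Y_l^2+(\operatorname{div}Y_l)Y_l)$.

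The $n$-th *cycle* of the auxiliary process on $\hat M^\Lambda$ leads from time $nT$ to time $(n+1)T$ in four steps.

1. Apply $f_n$ to $x$.
2. Apply $\Psi$.
3. Diffuse for a duration $T$ with generator $\Delta_Y$, where $Y$ consists of the $\partial/\partial\theta_i^h$.
4. Diffuse for a short duration $\tau$ with generator $\Delta_Y$, where $Y$ consists of the $\partial/\partial\theta_i^h$ and the $S_i^h$.

Steps 2–4 preserve $m$ and move $x$ only along its stable leaf. The process preserves positive $\mathcal C^{r-2}$ densities, by the differentiability of stochastic flows [15]. During a diffusion step, a density $e^u$ satisfies
$$\partial_tu=\Delta_Yu+\sum_l(Y_lu)^2\tag{9}$$
Let $\mathcal B=\Delta_Y+2\sum(Y_lu)Y_l$ be the linearized operator. We shall use the maximum principle for $\partial_t-\mathcal B$, together with the identities
$$(\partial_t-\mathcal B)\varphi^2=2\varphi(\partial_t-\mathcal B)\varphi-2\sum_l(Y_l\varphi)^2,\qquad[Z_i,\Delta_Y]=2\sum_lY_l[Z_i,Y_l]+Z_i'\tag{10}$$
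where $(Z_i')$ is a quasilocal family of vector fields.

**9. Theorem B.**

*Start the auxiliary process at time $-nT$. Let $e^{u^n}$ and $h_B^n$ be the densities at time $0$ obtained from the initial densities $1$ and $B$. There are $\gamma,C>0$ such that, for every $\delta>0$ and sufficiently small $\epsilon$, all admissible systems satisfy*
$$|u^n|_d\le\delta,\qquad\|u^{n+1}-u^n\|_{\mathcal C^{r-5}}\le CN^Ce^{-\gamma n}$$
$$\sup|h_B^ne^{-u^n}-m(B)|\le CN^{1/2}e^{-\gamma n}\operatorname{Lip}(B)$$
*Derivatives with respect to the parameters are included in the norms.*

We call the process *$\delta$-regular* as long as its density $e^u$ satisfies $|u|_d\le\delta$, intermediate times included. Sections 10–18 show that a $\delta$-regular process forgets its initial condition at a rate independent of $N$. Section 19 deduces from this that regularity persists.

The constants are chosen in the following order: $k$ and $\eta$ (Section 10); the metric and $\tau$ (Section 12); $L,\alpha,R$ (Section 17); $T$; $s_0$ (Section 17); $n_1$ (Section 18); $p$ (Section 19); then $\delta$, and finally $\epsilon$. Our bounds do not deteriorate when $\delta$ and $\epsilon$ are decreased.

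**10. Transversality at one site.**

Consider one uncoupled site, and put $E=E^s\oplus\mathbf R^\ell\subset T\hat M$. Let $\beta$ be the continuous 1-form with $\beta(\mathcal X)=1$ and kernel $E\oplus E^u$. For $w\in\mathbf T$ define
$$\Psi_w(x,\theta)=\Psi^{-1}(x,\theta+w),\qquad\beta_w=\Psi_w^*\beta$$
Since $E$ is integrable and invariant under $(g^t)$, the map $\Psi_w$ preserves $E$, and preserves $\mathcal X$ modulo $E$. Thus $\beta_w(\mathcal X)=1$. We give $w$ the law of the displacement in step 3.

*There are $k$ and $c>0$, independent of $T\ge2$, and measure preserving maps $w\mapsto w^1,\dots,w^k$, such that for all $z$ and $w$ two of the forms $\beta_{w^j}(z)$ differ in norm by at least $c$.*

To see this, note that $\beta_w(x,\theta)$ is obtained by stable holonomy from the value of $\beta$ at the $M$-component of $\Psi^{-1}(x,\theta+w)$. The flow of $K^h$ moves $x$ along an orbit of $S^h$, for a time which takes all values in $[-1,1]$ as $\theta^h$ varies. Hence these $M$-components cover a neighborhood of $x$ in its stable leaf.

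Suppose that $\beta_w(z)$ is independent of $w$ for some $z$. Then $\beta$ is holonomy invariant on an open piece of a stable leaf. Applying $g^{-t}$ and passing to a limit, we find that it is holonomy invariant on a whole leaf, and then on all leaves by density. Stable holonomies thus preserve $E^u$ inside the center-unstable leaves. This is joint integrability, contrary to (H1).

By compactness, $w\mapsto\beta_w(z)$ has oscillation at least $c$ on every sufficiently dense subset of $\mathbf T$. For $T\ge2$ each coordinate of $w$ has density between $1/2$ and $2$ with respect to the uniform law. Conjugate the rotations by multiples of $2\pi/k_0$ by its distribution function. This gives $k=k_0^\ell$ measure preserving maps such that $\{w^1,\dots,w^k\}$ is always $C/k_0$-dense, and the claim follows.

The number $k$ does not depend on the metric. We put
$$\lambda=1-\frac1{8k},\qquad e^{-\gamma_0}=\lambda^{1/4},\qquad\eta=\frac{\gamma_0}{2r}$$

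**11. Lemma.**

*Let $e^U$ evolve under the auxiliary process, and let $e^\varphi$ evolve from smooth initial data under the process of one uncoupled site. Both may depend on additional variables $y_i\in\hat M$ which do not move. Put $u=U-\sum_i\varphi(z_i,y_i)$, with initial value $u_0$.*

(a) *If $\varphi=0$, $p\ge d$, and $|u|_d\le2^{-p}$ throughout a cycle, then $|u|_p\le C(|u_0|_p+o(1))$ throughout this cycle, with $C$ independent of $p$.*

(b) *Given $\varphi$ and $n$, we have $|u|_d\le C(|u_0|_d+o(1))$ throughout $n$ cycles, provided $|u_0|_d$ and $\epsilon$ are small enough. With $\varphi=0$, the same holds for $t\le1$ for the product heat semigroup $Q_t$ generated by $\operatorname{div}_m\nabla$.*

The weights satisfy
$$\langle i+j\rangle_p\le e^{|j|}\langle i\rangle_p,\qquad\langle i+j\rangle_p\le2^p(\langle i\rangle_p+\langle j\rangle_p)$$
By the first inequality, quasilocal families act on the weighted $\ell^2$ spaces with bounds independent of $p$. Each of steps 1 and 2 replaces $u$ by $u\circ\Phi+\sum v_i$, where $\Phi$ is quasilocal and $v$ is small of order 2. The chain rule gives the required estimate.

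In a diffusion step put $U^0=U-u$. Then
$$\partial_tu=\Delta_Yu+\sum_l(2Y_lU^0+Y_lu)Y_lu+\sum_iv_i$$
with $v$ small of order 2. Let $\mathcal B$ be associated with $U$. By (10), $(\partial_t-\mathcal B)Z_jZ_iu$ is a sum of terms of four kinds:

- third derivatives $Y_lZ_{j'}Z_{i'}u$, contracted with a quasilocal family;
- first and second derivatives of $u$, contracted with quasilocal families and multiplied by bounded factors such as $Y_lU$;
- the small term $Z_jZ_i\sum v_l$;
- the quadratic term $2\sum_l(Z_jY_lu)(Y_lZ_iu)$.

By the second inequality for the weights, the quadratic term has weighted $\ell^2$ norm in $j$ at most $C2^p|u|_d|u|_p$. The equation for $Z_iu$ contains only terms of the second and third kinds. For a site $o$ put
$$q_o=\sum_ie^{-|i-o|}\Big[(Z_iu)^2+\sum_j\langle i-j\rangle_p^2(Z_jZ_iu)^2\Big]$$
Then $\sup_o\sup q_o$ is comparable to $|u|_p^2$. In $(\partial_t-\mathcal B)q_o$, the third derivatives are absorbed by the negative term in (10), using Schur's test. As long as $|u|_d\le1$ we obtain
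$$(\partial_t-\mathcal B)q_o\le C(1+2^p|u|_d)\,|u|_p^2+o(1)$$
The maximum principle gives (a). With $p=d$ and a continuity argument it gives (b). ∎

**12. Lemma.**

*The metric and $\tau$ can be chosen so that the following holds for large $T$ and small $\delta,\epsilon$. If the process starts from $m$ and is $\delta$-regular for $n$ cycles, then at the end of these cycles*
$$\|u\|_{\mathcal C^{r-4}}\le CN^Ce^{\eta n}$$

Let $\eta'>0$ be small. On one uncoupled site we have $T\hat M/E\simeq\mathbf R\mathcal X\oplus E^u$. The map induced by $T\Psi^{-1}$ fixes $\mathcal X$, so it consists of a bounded map of $E^u$ and a shear $E^u\to\mathbf R\mathcal X$. Take a continuous metric making the splitting orthogonal, with $|\mathcal X|=1$. Multiply it on $E^u$ by a large constant, which makes the shear small, and approximate it by a smooth metric. Since $g^{-T}$ contracts $E^u$, the map induced by $g^{-T}\Psi^{-1}$ on $T\hat M/E$ then has norm at most $1+\eta'$ for large $T$.

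On the lattice let $\Phi=(\Psi f_n)^{-1}$. Let $\pi$ be the orthogonal projection whose kernel is spanned by the $S_{n,l}$ and the angular directions. For small $\epsilon$ we get $\|\pi T\Phi\|\le1+2\eta'$.

The function $u$ and its first two derivatives are bounded by $CN$. For $3\le q\le r-4$ we argue by induction, and put
$$D_q=\sum_{|I|=q}(Z_Iu)^2,\qquad D_q'=\sum_l\sum_{|I|=q}(Y_lZ_Iu)^2$$
Let $K$ denote any polynomial, of degree bounded in terms of $r$, in $N$ and in the supremum over the $n$ cycles of the derivatives of order $<q$. In step 4 we claim that
$$\begin{aligned}(\partial_t-\mathcal B)D_q&\le CD_q+K\\ (\partial_t-\mathcal B)D_{q-1}&\le-D'_{q-1}+K\\ (\partial_t-\mathcal B)D'_{q-1}&\le K(D'_{q-1}+1)\end{aligned}\tag{11}$$
with $C$ independent of $N$, $T$ and $\tau$.

For the first line, apply $Z_I$ to (9). By (10), the terms of order $q+1$ other than $\mathcal BZ_Iu$ have the form $Y_lZ_{I'}u$, and they are absorbed by $-2D'_q$. The terms of order $q$ arise by letting a quasilocal family, possibly with bounded factors $Y_lu$, or the matrix $(Z_iY_lu)$, act on one or two of the indices. These are bounded operators on $\ell^2$. All other terms have lower order. The second line is obtained in the same way, keeping half of the negative term.

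For the third line apply $Y_lZ_I$, with $|I|=q-1$, and use 7(b). Every remaining term of order $q+1$ contains two factors $Y$, and is absorbed by the negative term in (10). Every term of order $q$ contains a factor $Y$, and is bounded by $K(D'_{q-1}+1)^{1/2}$. This proves (11).

Choose $\tau$ with $e^{C\tau}\le1+\eta'$. Then step 4 multiplies $\sup D_q$ by at most $1+\eta'$, up to an additive $K$. The maximum principle applied to $tD'_{q-1}+(1+K)D_{q-1}$ gives $D'_{q-1}\le K$ at the end of this step.

Thus, when the next cycle begins, the components of $\nabla^qu$ with an argument in $\ker\pi$ are bounded by $K$. It follows that steps 1 and 2 replace $\sup D_q^{1/2}$ by at most $\|\pi T\Phi\|^q\sup D_q^{1/2}+K$.

In step 3 the commutators vanish and the matrix $(Z_iY_lu)$ has norm $O(\delta)$. For small $\delta$ this gives $(\partial_t-\mathcal B)D_q\le(\eta'/T)D_q+K$.

Altogether a cycle replaces $\sup D_q$ by at most $e^{C_r\eta'}\sup D_q+K$, where $C_r$ depends only on $r$. Induction on $q$ proves the lemma if $\eta'$ is small enough. ∎

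Omitting the quadratic terms, and starting the induction from the maximum principle, we obtain the same estimates for the linear evolution of an arbitrary function.

**13. Lemma.**

*Let $\mathcal L$ be the action on densities of a cycle of one uncoupled site. For large $T$,*
$$\|\mathcal L^n\varphi-m(\varphi)\|_{\mathcal C^2}\le C_T\lambda^n\|\varphi\|_{\mathcal C^3}$$

From here through Section 17, the constants $C,c$ are independent of $T$ unless written $C_T$. Let $\|\psi\|_{\mathcal C^1}\le1$ and $\psi_j=\mathcal L^{*j}\psi$, so that $\|\psi_j\|_{\mathcal C^1}\le e^{CTj}$.

Steps 3 and 4 commute. Steps 2 and 4 multiply the supremum of the gradient along $E$ by at most $C$. Steps 1 and 3 act on different variables, and together they multiply it by at most $Ce^{-cT}$. Hence the gradient of $\psi_j$ along $E$ is at most $C_Te^{-cTj}$.

Steps 2–4 move a point by a bounded mean distance along the leaves of $E$. Therefore $|\psi_{j+1}-\psi_j\circ g^T|\le C_Te^{-cTj}$. Let $\bar\psi_j$ be the average of $\psi_j$ over $\theta$. Summing, we get for $n\ge j$
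$$|\psi_n-\bar\psi_j\circ g^{(n-j)T}|\le C_Te^{-cTj}$$
Take for $j$ a small fixed fraction of $n$ and use (2). We find that $\mathcal L^n\varphi-m(\varphi)$ has norm at most $C_Te^{-cTn}\|\varphi\|_{\mathcal C^1}$ in the dual of $\mathcal C^1$. By the remark after Lemma 12, its $\mathcal C^3$ norm is at most $C_Te^{\eta n}\|\varphi\|_{\mathcal C^3}$. Interpolation gives the lemma for large $T$. ∎

**14. Entropy, information and transport.**

In Sections 14–18 the parameters are fixed, and $\mu,\nu,\dots$ are probability measures on $\hat M^\Lambda$ with positive $\mathcal C^3$ densities. We call $\mu=e^um$ *regular* if $u$ is $\mathcal C^5$ and $|u|_d\le1$.

A *product cometric* is a quadratic form $G(d\varphi)=\sum(\tilde Z_j\varphi)^2$, where the $\tilde Z_j$ are one-site fields which are uniformly $\mathcal C^5$ and uniformly spanning. We write $G\xi$ for the vector dual to the covector $\xi$, and $G_0$ for the Riemannian cometric. For $\nu=h\mu$ put
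$$H(\nu|\mu)=\nu(\log h),\qquad I_G(\nu|\mu)=\nu\big(G(d\log h)\big)$$
Let $W_G$ be the quadratic Wasserstein distance for the metric dual to $G$. We omit the index $G_0$, and omit $\mu$ when it is clear. Recall that $H$ and $W^2$ are jointly convex, and that Markov kernels decrease $H$. A curve $\nu_t$ transported by vector fields $v_t$ has $W$-length at most $\int\nu_t(|v_t|^2)^{1/2}dt$.

Consider a diffusion with generator $\sum Y_l^2+Y_0$. We assume that $(Y_l)$ is quasilocal of order 3. The drift $Y_0$ may depend on time; its components are bounded, and its derivative is bounded in operator norm. Let $\nu_t,\nu_t',\mu_t$ evolve under this diffusion, with $\mu_t$ regular. Below, $K$ depends on these bounds and on $G$, but not on $N$.

Examples are $Q_t$, the diffusions generated by $\mathcal B$, and the semigroup $P_t^G$ generated by $\varphi\mapsto\operatorname{div}_\mu(G\,d\varphi)$ for a regular $\mu$. The last one is symmetric with respect to $\mu$. We write $P_t=P_t^{G_0}$.

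(a) The operator $\sum\operatorname{Lie}_{Y_l}^2+\operatorname{Lie}_{Y_0}$ applied to the metric dual to $G$ is at most $K$ times this metric, by Schur's test. By Itô's formula, the stochastic flow multiplies the mean square length of a vector by at most $e^{Kt}$. If $\Pi_t$ is the transition operator, it follows that
$$W_G(\nu_t,\nu_t')^2\le e^{Kt}W_G(\nu_0,\nu_0')^2,\qquad G(d\Pi_t\varphi)\le e^{Kt}\Pi_tG(d\varphi)\tag{12}$$

(b) Write $\nu_t=h\mu_t$ and $\psi=\log h$. Then
$$\frac d{dt}H(\nu_t|\mu_t)=-\nu_t\Big(\sum_l(Y_l\psi)^2\Big),\qquad I_G(\nu_t|\mu_t)\le e^{Kt}I_G(\nu_0|\mu_0)\tag{13}$$
Indeed $\partial_th=\mathcal Ah$, where $\mathcal A=\sum Y_l^2+Y_0'$ and $Y_0'=-Y_0+2\sum(\operatorname{div}_{\mu_t}Y_l)Y_l$. Also $\frac d{dt}\mu_t(\varphi)=\mu_t((\partial_t-\mathcal A)\varphi)$ for every $\varphi$. The first formula follows. For the second, a direct computation gives
$$(\partial_t-\mathcal A)\big(hG(d\psi)\big)=-2h\sum(Y_l\tilde Z_j\psi)^2+4\sum\tilde Z_j\psi\;Y_l\big(h[\tilde Z_j,Y_l]\psi\big)$$
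$$+2h\sum_j\tilde Z_j\psi\Big(\sum_l[[\tilde Z_j,Y_l],Y_l]+[\tilde Z_j,Y_0']\Big)\psi$$
The last term is at most $KhG(d\psi)$. After integration by parts, the middle term contributes
$$-4\nu_t\Big(\sum[\tilde Z_j,Y_l]\psi\;(Y_l+\operatorname{div}_{\mu_t}Y_l)\tilde Z_j\psi\Big)$$
By Schur's test this is absorbed by the first term, up to $KI_G$.

(c) We have
$$H(P_t^G\nu|\mu)\le H(\nu'|\mu)+\frac{e^{Kt}}{4t}W_G(\nu,\nu')^2\tag{14}$$
and the same bound, with $G=G_0$, holds for $H(Q_t\nu|Q_t\mu)$. To prove this let $\Pi$ be either semigroup. Following [21], differentiate $\Pi_s\log\Pi_{t-s}e^\varphi$ with respect to $s$ along a geodesic from $z'$ to $z$, and use (12). This gives
$$\Pi_t\varphi(z)\le\log\Pi_te^\varphi(z')+e^{Kt}\operatorname{dist}_G(z,z')^2/4t$$
Integrate against an optimal coupling of $\nu$ and $\nu'$. Then apply twice the formula $H(\nu|\mu)=\sup_\varphi[\nu(\varphi)-\log\mu(e^\varphi)]$.

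(d) A regular $\mu$ has Bakry–Émery curvature at least $-C$. The HWI inequality ([18]; [26], Corollary 20.13) therefore reads
$$H(\nu)\le H(\nu')+W(\nu,\nu')I(\nu)^{1/2}+CW(\nu,\nu')^2\tag{15}$$

(e) For $0<\alpha\le1/4$ define
$$\mathcal E(\nu)=\sup_{0<s\le1}s^\alpha H(P_s\nu|\mu)$$
This plays the role of a squared Sobolev norm of negative order, but it grows only linearly with $N$. Suppose that a decreasing function satisfies $0\le H(t)\le H_1t^{-\alpha}$ on $(0,s]$. The Cauchy–Schwarz inequality on dyadic intervals gives
$$\Big(\int_0^s|H'(t)|^{1/2}dt\Big)^2\le CH_1s^{1-\alpha}\tag{16}$$
The curve $P_t^G\nu=h_t\mu$ is transported by $-G\,d\log h_t$. Hence
$$W(\nu,P_s\nu)^2\le Cs^{1-\alpha}\mathcal E(\nu)\tag{17}$$
The constants in (16) and (17) do not depend on $\alpha$.

**15. Reversal of a cycle.**

Consider a $\delta$-regular cycle. Let $\mu^-,\mu,\mu^+$ be the laws at its beginning, after step 3, and at its end. If $h$ is another solution of the forward equation, then $(\partial_t-\mathcal B)(he^{-u})=0$ during the diffusion steps. So the final value of $he^{-u}$ is the integral of its initial value against a Markov kernel $\mathcal R$. This kernel runs the steps backwards, with generator $\mathcal B$ in the diffusions, and $\mathcal R\mu^+=\mu^-$.

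Let $\mathcal D$ be the reversal of step 4. The reversal of step 3 is a stochastic equation with additive noise and drift $2\nabla_\theta u$. Fix the noise, and let $w\in\mathbf T^\Lambda$ be its total displacement. The solution map differs from the translation by $w$ by at most $C_T\delta$ at each site. Its derivative differs from the identity by at most $C_T\delta$ in operator norm. Composing it with $(\Psi f_n)^{-1}$ we obtain a random map $\Phi$ such that
$$\mathcal R\nu=\mathbf E\,\Phi_*\mathcal D\nu,\qquad\mathbf E\,\Phi_*\mu=\mu^-$$
As $\delta,\epsilon\to0$, $T\Phi$ tends in operator norm to the derivative of the product of the maps $g^{-T}\Psi_{w_i}$, uniformly in the noise.

Let $R$ be large, and take $T$ so large that $\|Tg^{-T}|E^u\|^2\le1/R$. On one site consider the continuous cometric
$$G(\xi)=\xi(\mathcal X)^2+R\big(\|\xi|E^u\|^2+\|\xi|E\|^2\big)$$
It satisfies $G\ge cG_0$ and
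$$G(\xi)\ge cR\operatorname{dist}(\xi,\mathbf R\beta)^2,\qquad|Tg^{-T}(G\xi)|^2\le CG(\xi)+C_T\|\xi|E\|^2$$
We replace $G$ by a smooth cometric so close to it that these inequalities persist.

On the lattice let $G_w$ be the sum of the $\Psi_{w_i}^*G$. Let $G_E(\xi)$ be the sum of the squares of $\xi$ on the one-site fields $S^h(x_i)$ and $\partial/\partial\theta_i^h$. Apply the maps $w\mapsto w^j$ of Section 10 at every site. For small $\delta,\epsilon$ we obtain
$$G_w\ge cG_0,\qquad\sum_{j=1}^kG_{w^j}\ge cR\,G_0\tag{18}$$
$$|T\Phi(G_w\xi)|^2\le CG_w(\xi)+C_TG_E(\xi)\tag{19}$$
We write $P_t^w$ for the $\mu$-symmetric semigroup of $G_w$. It is fast in all directions but one at each site. The next lemma says that on average it dissipates a fixed fraction of the entropy carried by small scales.

**16. Lemma.**

*If $t$ is small enough, depending on $R$ and $T$, then for all $\nu,\nu'$*
$$\mathbf E\,H(P_t^w\nu)\le\Big(1-\frac1{4k}\Big)H(\nu)+H(\nu')+\frac C{Rt}W(\nu,\nu')^2$$

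Fix $w$, and let $G_j,I_j,P^j$ correspond to $w^j$. Take $t$ so small that $Rt\le1$ and $e^{Kkt}\le2$ for all the constants $K$ involved. Put
$$\Pi_j=P_t^1\cdots P_t^j,\qquad\Delta_j=H(\nu)-H(P_t^j\nu),\qquad\Delta=H(\nu)-H(\Pi_k\nu)$$
Let $P_s^j\nu=h_s\mu$, and let $\Pi=\Pi_{j-1}$ act on densities with respect to $\mu$. Then
$$-\frac d{ds}H(\Pi P_s^j\nu)=\mu\big(G_j(d\,\Pi^*\log\Pi h_s,\,dh_s)\big)\le\big(2I_j(\Pi P_s^j\nu)\,I_j(P_s^j\nu)\big)^{1/2}\le2I_j(P_s^j\nu)$$
Here we used the Cauchy–Schwarz inequality, the gradient bound (12) for $\Pi^*$, and (13). Integration over $s\le t$ gives $H(\Pi_{j-1}\nu)-H(\Pi_j\nu)\le2\Delta_j$. Therefore
$$\Delta\le2\sum_j\Delta_j$$

Now follow the evolution from $\nu$ to $\Pi_k\nu$. By (13), $tI_j(\Pi_k\nu)$ is at most twice the entropy lost while $P^j$ acts. Summing over $j$ and using (18), we get $cRt\,I(\Pi_k\nu)\le2\Delta$. By (15) and (12),
$$H(\Pi_k\nu)\le H(\Pi_k\nu')+\Delta+\frac C{Rt}W(\nu,\nu')^2$$
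It follows that
$$H(\nu)\le H(\nu')+4\sum_j\Delta_j+\frac C{Rt}W(\nu,\nu')^2$$
Each $w^j$ has the law of $w$, so the lemma follows on taking expectations. ∎

**17. Proposition.**

*There is $\alpha>0$, and for large $T$ there is $s_0>0$, such that for small $\delta,\epsilon$ every $\delta$-regular cycle satisfies*
$$s^\alpha H(P_s\mathcal R\nu|\mu^-)\le\lambda\,\mathcal E(\nu)\qquad\text{for }s\le s_0$$

In this statement and its proof, $P$, $H$, $I$ and $\mathcal E$ refer to $\mu^+$, $\mu$ or $\mu^-$, according to the stage reached. Let $L$ and $L_1$ be large numbers. Put $H_*=s^{-\alpha}\mathcal E(\nu)$, $\sigma=s/L$, and
$$\nu_1=P_{s/L_1}\nu,\qquad\nu_2=\mathcal D\nu_1,\qquad\nu_w=P_\sigma^w\nu_2$$
We shall compare $\mathcal R\nu$ with $\mathbf E\,\Phi_*\nu_w$.

*The size of $\nu_2$.* Clearly $\mathcal E(\nu_1)\le\mathcal E(\nu)$. Apply (14) with $\nu'=\mathcal DP_{t/L}\nu_1$, and use (12) and (17). For $t\le1$ this gives
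$$H(P_t\nu_2)\le H(P_{t/L}\nu_1)+\frac CtW(\nu_1,P_{t/L}\nu_1)^2\le(L^\alpha+CL^{-1/2})\,t^{-\alpha}\mathcal E(\nu)\tag{20}$$
We shall take $L$ large and then $\alpha$ small, so that $L^{2\alpha}\le2$ and $\mathcal E(\nu_2)\le2\mathcal E(\nu)$.

*Information in the stable direction.* We have $H(\nu_1)\le L_1H_*$, and (13) gives $I(\nu_1)\le CL_1^2H_*/s$. The latter bound persists, up to a constant, while $\mathcal D$ acts. In the last time interval of length $\sqrt s$ of this diffusion, there is an instant at which the rate of entropy loss is at most $L_1H_*/\sqrt s$. The fields $Y_l$ are close to the one-site fields, so that $G_E(\xi)\le2\sum\xi(Y_l)^2+o(1)|\xi|^2$. At that instant, for any $\zeta>0$, we thus have
$$sI_{G_E+\zeta G_0}\le\omega H_*,\qquad\omega=2L_1\sqrt s+C(\zeta+o(1))L_1^2$$
If $s_0$ is small enough in terms of $\zeta$, $R$ and $T$, then (13) shows that this information at most doubles during a further time $\sqrt s+s$. Hence
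$$sI_{G_E}(P_t^w\nu_2)\le2\omega H_*\qquad\text{for }t\le s\tag{21}$$

*Transport.* Apply (14) with $G=G_w$ and $\nu'=P_t\nu_2$. With (17) and (18) this gives $H(P_t^w\nu_2)\le Ct^{-\alpha}\mathcal E(\nu)$ for $t\le s_0$. We estimate the length of the curve $t\mapsto\Phi_*P_t^w\nu_2$ by (19), (16) and (21):
$$W(\Phi_*\nu_2,\Phi_*\nu_w)^2\le\Big(\int_0^\sigma(CI_{G_w}+C_TI_{G_E})^{1/2}dt\Big)^2\le(CL^{-1/2}+C_T\omega)\,sH_*$$
Also $W(\mathcal R\nu,\mathcal R\nu_1)^2\le C_TL_1^{-1/2}sH_*$ by (17). Joint convexity gives $H(\mathbf E\,\Phi_*\nu_w|\mu^-)\le\mathbf E\,H(\nu_w|\mu)$. Therefore, by (14),
$$H(P_s\mathcal R\nu)\le\mathbf E\,H(\nu_w)+\big(CL^{-1/2}+C_T\omega+C_TL_1^{-1/2}\big)H_*\tag{22}$$

*Dissipation.* Put $\nu_3=P_{\sigma/L}\nu_2$. By (14), (12), (18) and (17),
$$H(\nu_w)\le H(P^w_{\sigma/2}\nu_3)+\frac C\sigma W(\nu_2,\nu_3)^2\le H(P^w_{\sigma/2}\nu_3)+CL^{-1/2}H_*$$
We apply Lemma 16 to $\nu_3$, with $t=\sigma/2$ and $\nu'=P_{s\sqrt R}\,\nu_2$. From (20) and (17) we have
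$$H(\nu_3)\le(L^{3\alpha}+CL^{-1/2})H_*,\qquad H(\nu')\le2R^{-\alpha/2}H_*,\qquad W(\nu_3,\nu')^2\le Cs\sqrt R\,H_*$$
Inserting the result in (22), we find that $H(P_s\mathcal R\nu)$ is at most $H_*$ times
$$\Big(1-\frac1{4k}\Big)L^{3\alpha}+CL^{-1/2}+2R^{-\alpha/2}+CLR^{-1/2}+C_T\big(L_1^{-1/2}+\omega\big)$$
Here $C$ does not depend on $L,\alpha,R,T$. Choose successively $L$ large, $\alpha$ small, $R$ large, $T$ large, $L_1$ large, and then $\zeta,s_0,\epsilon$ small. The expression is then at most $\lambda$. ∎

**18. Proposition.**

*Let $\delta,\epsilon$ be small, and let the process be $\delta$-regular for $n$ cycles, with initial law $\mu_0$ and final law $\mu_n=e^um$. If $h_B$ is the final density obtained from $B\mu_0$, then*
$$\sup|h_Be^{-u}-\mu_0(B)|\le CN^{1/2}e^{-\gamma_0n}\operatorname{Lip}(B)$$

Write $\mathcal R^n$ for the composition of the $n$ reversed cycles. We first prove two estimates concerning large scales.

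*First estimate.* If $\mu=e^um$ with $|u|_d\le\delta$, and $\sigma\le1$, then
$$W(\nu,\mu)^2\le C\sigma^{1-\alpha}\mathcal E(\nu)+CW(Q_\sigma\nu,Q_\sigma\mu)^2\tag{23}$$
Indeed, by Lemma 11(b), $Q_t\mu=e^{u_t}m$ is regular. The flow $\Theta_t$ of $-\nabla u_t$ is therefore uniformly bi-Lipschitz, and it carries $\mu$ to $Q_t\mu$. The curve $(\Theta_t^{-1})_*Q_t\nu$ has speed at most $CI(Q_t\nu|Q_t\mu)^{1/2}$. By (14) and (17), $H(Q_t\nu|Q_t\mu)\le Ct^{-\alpha}\mathcal E(\nu)$. Now (16) gives (23).

*Second estimate.* For each $\sigma$ there is $C_\sigma$ with the following property. Given $n_1$, if $\delta,\epsilon$ are small enough, then
$$W(Q_\sigma\mathcal R^n\nu,Q_\sigma\mu_0)\le C_\sigma\lambda^nW(\nu,\mu_n)\qquad\text{for }n\le n_1\tag{24}$$
For $n$ below a threshold $n_0(\sigma)$ this follows from the Lipschitz bounds for $\mathcal D$, $\Phi$ and $Q_\sigma$. Let then $n\ge n_0(\sigma)$, and let $p_\sigma$ be the one-site heat kernel. The kernel $Q_\sigma\mathcal R^n$ sends a point $z$ to a measure $\pi_z=e^{v(z,y)}m(dy)$, where
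$$e^{v(\cdot,y)}=h_Be^{-u},\qquad B=\prod_ip_\sigma(\cdot,y_i)$$
Apply Lemma 11(b) with $e^\varphi$ starting from $p_\sigma$, and then Lemma 13. We obtain $|v|_d\le C_\sigma\lambda^n$ for small $\delta,\epsilon$, with derivatives in both $z$ and $y$ included. If $n_0$ is large, this bound is small.

The measure $\pi_z$ then has a spectral gap independent of $N$, by the following standard argument (see [16]). Let $\mathcal A_i=\operatorname{div}_{\pi_z}\nabla_i$ act in the variable $y_i$, and $\mathcal A=\sum\mathcal A_i$. The one-site spectral gap gives $\pi_z((\mathcal A_i\chi)^2)\ge c\,\pi_z(|\nabla_i\chi|^2)$. For $i\ne j$ we have
$$\pi_z(\mathcal A_i\chi\;\mathcal A_j\chi)=\pi_z\big(|\nabla_i\nabla_j\chi|^2-\nabla_i\nabla_jv(\nabla_i\chi,\nabla_j\chi)\big)$$
Summing, we get $\pi_z((\mathcal A\chi)^2)\ge\frac c2\pi_z(|\nabla\chi|^2)$.

Let $z$ move with velocity $\dot z$, and put $\psi=\dot z\cdot\nabla_zv$. Then $\pi_z(\psi)=0$ and $|\nabla_y\psi|\le C_\sigma\lambda^n|\dot z|$. The measure $\pi_z$ is transported by $\nabla\chi$, where $\mathcal A\chi=-\psi$. By the spectral gap, $\pi_z(|\nabla\chi|^2)\le C\pi_z(|\nabla_y\psi|^2)$. Thus $W(\pi_z,\pi_{z'})\le C_\sigma\lambda^n\operatorname{dist}(z,z')$, which gives (24).

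*Conclusion.* Let $\mathcal E_n=\mathcal E(\mathcal R^n\nu)$, and let $W_n$ be the distance from $\mathcal R^n\nu$ to the law of the process at the corresponding time. Use Proposition 17 for $s\le s_0$, and (14) with $\nu'$ equal to this law for $s\ge s_0$. This gives
$$\mathcal E_n\le\max\big(\lambda\mathcal E_{n-1},\,Cs_0^{-1}W_n^2\big)$$
By (23) and (24) we have, for $n\le n_1$,
$$W_n^2\le C\sigma^{1-\alpha}\mathcal E_n+C_\sigma\lambda^nW_0^2$$
Fix $\sigma$ so that $C^2s_0^{-1}\sigma^{1-\alpha}\le1/2$. Since $\mathcal E_n$ is finite, we obtain
$$\mathcal E_n+W_n^2\le C\lambda^n(\mathcal E_0+W_0^2)\qquad\text{for }n\le n_1$$
with $C$ independent of $n_1$. Fix $n_1$ with $C\lambda^{n_1/2}\le1$. Iteration gives $W_n^2\le C\lambda^{n/2}(\mathcal E_0+W_0^2)$ for all $n$.

For every $\nu$ we have $W_0^2\le CN$. Moreover $W(\nu,Q_s\nu)^2\le CNs$ and $H(Q_s\nu|\mu_n)\le CN\log(2/s)$, so that $\mathcal E_0\le CN$ by (14). Finally $\nu(h_Be^{-u})=(\mathcal R^n\nu)(B)$, which differs from $\mu_0(B)$ by at most $W_n\operatorname{Lip}(B)$. Letting $\nu$ tend to a point mass proves the proposition. ∎

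**19. Proof of Theorem B.**

We shall fix a large $p$, and may assume that $\delta\le2^{-p}$ is small enough for the preceding results. By Lemma 11(b) there is $\delta'>0$ such that, for small $\epsilon$, a cycle which begins with $|u|_d\le\delta'$ is $\delta$-regular.

We prove by induction on $n$ that $|u^n|_d\le\delta'$, simultaneously for all finite $\Lambda$ and all admissible systems. Assume this up to $n$. Time translates of admissible systems are admissible, so every process started from $m$ is $\delta$-regular for $n+1$ cycles. For $j\le n+1$, Lemmas 11(a) and 12 give
$$|u^j|_p\le C_1^j\,o(1),\qquad\|u^j\|_{\mathcal C^{r-4}}\le CN^Ce^{\eta j}\tag{25}$$
with $C_1$ independent of $p$.

Let $j\le n$ and $-(j+1)T\le t\le-jT$. Switch off the coupling before time $t$, which gives another admissible system. Start its process from $m$ at time $-(j+1)T$, and let $e^{u(t)}$ be the density at time $0$. By 7(a), steps 2–4 do not depend on $t$. Since these steps and $(g^t)$ preserve $m$, the function $u(t)$ interpolates between $u^{j+1}$ and $u^j$. Differentiating step 1 of the first cycle, we find
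$$\partial_tu(t)=h_Be^{-u(t)},\qquad B=(\operatorname{div}F_t)\circ g^{t+(j+1)T}$$
Here $m(B)=0$ and $\operatorname{Lip}(B)\le CN$. By Proposition 18,
$$\sup|u^{j+1}-u^j|\le CN^Ce^{-\gamma_0j}\tag{26}$$

We now remove the powers of $N$. Fix an index $i$, and let $u^{j,R}$ be obtained from $u^j$ by putting $b_l=0$ for $|l-i|>R$, where $R\ge1$. By 7(a), this function belongs to an admissible system with at most $CR^d$ sites. Interpolation between (25) and (26), in the variables of two sites, gives
$$|Z_lZ_i(u^{j+1,R}-u^{j,R})|\le CR^Ce^{-\gamma_0j/4}\tag{27}$$
The seminorm $|u^j|_p$ controls the derivatives $\partial_{b_l}Z_iu^j$. Hence $|Z_i(u^{j,R+1}-u^{j,R})|\le C_pC_1^jR^{d-p}$. Interpolation with (25) gives
$$|Z_lZ_i(u^{j,R+1}-u^{j,R})|\le C_p\big(C_1^je^{\eta j}R^{C-p}\big)^{1/2}\tag{28}$$
and likewise for $u^{j+1}$.

Use (27) with $R\approx e^{cj}$, where $c$ is so small that $R^C\le Ce^{\gamma_0j/8}$. Then sum (28) over all larger radii. If $p$ is large we obtain
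$$|Z_lZ_i(u^{j+1}-u^j)|\le C_pe^{-\gamma_0j/8}$$
The same bound holds for first derivatives. By (25), the left-hand side is also at most $C_pC_1^j(1+|l-i|)^{-p}$. Take the geometric mean of the two bounds, with weight $2d/p$ on the second. For large $p$ the result is at most $C_pe^{-\gamma_0j/16}(1+|l-i|)^{-2d}$. We fix such a $p$, and have proved that
$$|u^{j+1}-u^j|_d\le Ce^{-\gamma_0j/16}\qquad\text{for }j\le n$$
with $C$ independent of $n,\delta,\epsilon$.

Choose $j_0$ such that the sum of these bounds over $j\ge j_0$ is at most $\delta'/2$. Then choose $\epsilon$ so small that (25) gives $|u^j|_d\le\delta'/2$ for $j\le j_0$. These choices do not depend on $n$. It follows that $|u^{n+1}|_d\le\delta'$, which completes the induction.

The second assertion of Theorem B follows by interpolation between (25) and (26), since $\eta<\gamma_0/(r-4)$. The third is Proposition 18. ∎

**20. Proof of Theorem A.**

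In this section $\gamma>0$ may decrease from line to line.

*Removing the noise.* Let $\Lambda$ be finite, and take an admissible system with $a_i=a$, $b_i=1$. Let $\rho_{n,j}$ be the law of $x$ at time $0$ when we start from $m$ at time $-nT$, run the auxiliary process until time $-jT$, and then follow the deterministic flow. In particular $\rho_{n,n}$ is the deterministic image of $m$. We claim that
$$\begin{aligned}|\rho_{n+1,j}(A)-\rho_{n,j}(A)|&\le CN^Ce^{-\gamma(n-j)}\sup|A|\\ |\rho_{n,j+1}(A)-\rho_{n,j}(A)|&\le CN^C2^{-j}[A]\end{aligned}\tag{29}$$
The first line comes from Theorem B. For the second, put $\psi=A\circ f_{-1}\circ\dots\circ f_{-j}$. The change of $\psi$ under steps 2–4 is an integral of terms $K^h\psi$ and $\Delta_Y\psi$. These are bounded by $CN[\psi]$, and $[\psi]\le2^{-j}[A]$ by 7(c).

The same argument applies to $r-5$ derivatives with respect to $a$. By Theorem B, such derivatives of a density $e^u$ are at most $CN^Ce^u$. For the terms $K^h\psi$ and $\Delta_Y\psi$ we use the second quantity in (8), and the remark after Lemma 12. The two differences in (29) thus have $\mathcal C^{r-5}$ norms at most
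$$CN^Ce^{-\gamma(n-j)+Cj}\|A\|_{\mathcal C^r},\qquad CN^C2^{-j}\|A\|_{\mathcal C^r}$$
Taking $j=\lfloor cn\rfloor$ with small $c$, we obtain a probability measure $\rho$ such that
$$\|\rho(A)-\rho_{n,\lfloor cn\rfloor}(A)\|_{\mathcal C^{r-5}}\le CN^Ce^{-\gamma n}\|A\|_{\mathcal C^r}\tag{30}$$
By (29), $\rho$ is also the limit of $\rho_{n,n}$.

*Mixing for finite $\Lambda$.* Consider the autonomous system (3), and call its measure $\rho_a$. We omit the index $a$ when it is fixed. The second line of (29) also holds for the initial measure $Bm$, with an extra factor $\sup|B|$. Taking $j=\lfloor n/2\rfloor$ and using the last assertion of Theorem B, we get
$$|m(B\cdot A\circ f^{nT})-m(B)\rho(A)|\le CN^Ce^{-\gamma n}\|B\|_{\mathcal C^1}(\sup|A|+[A])\tag{31}$$
Taking for $B$ the density of $f^t_*m$ shows that $\rho$ is invariant under the flow. Replacing $A$ by $A\circ f^{t'}$, with $0\le t'\le T$, gives the first half of (4), with a factor $N^C$.

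By 7(c), the seminorm $[B\circ f^{t'}\cdot A\circ f^t]$ is at most $CN^C\|A\|_{\mathcal C^2}\|B\|_{\mathcal C^2}$, uniformly in $t\ge0$. So (31) gives
$$|m(B\circ f^s\cdot A\circ f^{s+t})-\rho(B\cdot A\circ f^t)|\le CN^Ce^{-\gamma s}\|A\|_{\mathcal C^2}\|B\|_{\mathcal C^2}\tag{32}$$
Take $s=ct$ with small $c$, and apply the first half of (4) to $B\circ f^s$. This proves the second half of (4), again with a factor $N^C$.

*Response for finite $\Lambda$.* By (30), $a\mapsto\rho_a(A)$ has $\mathcal C^{r-5}$ norm at most $CN^C\|A\|_{\mathcal C^r}$. Fix $a_0$. Let $F$ be the vector field (3) at $a_0$, and let $\rho'=d\rho_a/da$ at $a_0$.

Consider the admissible system which uses the parameter $a$ before time $-nT$ and $a_0$ afterwards. Its limit measure gives $A$ the expectation $\rho_a(A\circ f_{a_0}^{nT})$. By 7(a), its approximation $\rho_{n,\lfloor cn\rfloor}$ does not depend on $a$. Hence (30), applied to $A\circ f_{a_0}^{t'}$, yields
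$$|\rho'(A\circ f_{a_0}^t)|\le CN^Ce^{-\gamma t}\|A\|_{\mathcal C^r}\tag{33}$$
Differentiating the invariance relation $\rho_a((F+(a-a_0)X)\psi)=0$ gives $\rho_{a_0}(X\psi)=-\rho'(F\psi)$. With $\psi=A\circ f_{a_0}^t$ this reads
$$\kappa_{a_0}(t)=-\rho'\big((FA)\circ f_{a_0}^t\big)=-\frac d{dt}\rho'(A\circ f_{a_0}^t)$$
By (33), we have $|\kappa_{a_0}(t)|\le CN^Ce^{-\gamma t}\|A\|_{\mathcal C^{r+1}}$, and the integral of $\kappa_{a_0}$ is $\rho'(A)$.

*Arbitrary $\Lambda$.* Let $f_R,\rho_R,\kappa_R$ correspond to the system in which $V_i,X_i$ are replaced by $0$ at distance $>R$ from the sites of the observables. The preceding results apply to it with $N\le C(1+D+R)^d$. Compare an orbit of $f$ with the orbit of $f_R$ from the same point, summing their distances over the sites with exponentially decreasing weights. Gronwall's inequality gives
$$\sup|A\circ f^t-A\circ f_R^t|\le C_Ae^{Ct-R/2}\tag{34}$$

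Use (34) and (31) with $t=cR$. We find $|\rho_{R+1}(A)-\rho_R(A)|\le C_Ae^{-\gamma R}$. The $\mathcal C^{r-5}$ norms of these functions of $a$ are at most $C_AR^C$, so by interpolation a bound of the same form holds in $\mathcal C^{r-6}$. Define $\rho(A)=\lim\rho_R(A)$. This proves (iii) and the smoothness asserted in (ii).

Taking instead $R=C't$ with large $C'$ gives the first half of (4). In particular $\rho$ is the weak limit of $f_*^tm$, and is an invariant probability measure.

For the second half of (4), replace $A\circ f^t$ by the local observable $A\circ f_R^t$ with $R=C't$. Its constant $C_{A\circ f_R^t}$ is at most $C_Ae^{Ct}$. By (iii) and (34) we may then replace both $\rho$ and the flow by their truncations at a larger multiple of $t$, with exponentially small errors. The result for finite $\Lambda$ now applies.

Truncating (32) at radius $C'(1+s+t)$ gives
$$m(A\circ f^s\cdot A\circ f^{s+t})-\rho(A)^2=O\big((1+s+t)^C(e^{-\gamma s}+e^{-\gamma t})\big)$$
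So the mean square deviation from $\rho(A)$ of the time average over $[0,t]$ is $O(t^{-1}\log t)$. The Borel–Cantelli lemma along $t=n^2$ proves (1) almost everywhere. A countable set of local observables is dense among continuous functions, and (i) follows.

Finally write $\kappa_R(t)=\rho_R(\psi_R)$, where $\psi_R$ is the derivative of $A\circ f_R^t$ along the truncated field $X$. Interpolating (34) with the bound $C_AR^Ce^{Ct}$ for second derivatives, we get $\sup|\psi_{R+1}-\psi_R|\le C_Ae^{Ct-\gamma R}$. For the same reason the sum over $i$ in (5) converges. Applying (iii) to the local observable $\psi_{\lfloor R/2\rfloor}$, we obtain
$$|\kappa_{R+1}(t)-\kappa_R(t)|\le C_Ae^{Ct-\gamma R}$$
and $\kappa_R(t)\to\kappa(t)$. For $R\le C't$ we have $|\kappa_R(t)|\le C_AR^Ce^{-\gamma t}$, and for larger $R$ we use the last display. Thus $|\kappa_R(t)|\le C_Ae^{-\gamma t}$ for all $R$. Formula (5) passes to the limit by dominated convergence. ∎

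**APPENDIX**

**Flows satisfying (H1) and (H2).**

Given $r$, take $n\ge3r$ and consider the polynomial $z^n-z^{n-1}-\dots-z-1$. Its roots are the solutions $z\ne1$ of $z^n(2-z)=1$. One root is real and larger than $3/2$. Rouché's theorem on circles of radius slightly larger than 1 shows that the others satisfy $|z|\le1$. The equation then gives $3^{-1/n}<|z|<1$.

The inverse of the companion matrix is thus a hyperbolic automorphism of the $n$-torus. It has one contracting eigenvalue, smaller than $2/3$, and its spectral radius is less than $3^{1/n}$. Since $\frac23\cdot3^{r/n}\le\frac23\cdot3^{1/3}<1$, its suspension under any smooth roof function close to 1 satisfies (H2). Such a suspension preserves a smooth volume.

By Plante [20], Theorem 3.7, a codimension one Anosov flow with jointly integrable strong bundles is a suspension with constant roof, so that its periods are commensurable. Hence (H1) holds as soon as two periodic orbits have incommensurable periods. Non-integrability is an open condition, so (H1) and (H2) hold for an open and dense set of roof functions near 1.
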